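\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warn}[theorem]{Warning}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\unit}{\mathbb I}
\newcommand{\vac}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\hB}{\widehat{\mathcal B}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
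\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Par}{\operatorname{Par}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\concept}[1]{\textbf{#1}}

\begin{document}

\title[Twisted restricted partition functions]{Twisted restricted partition functions of vertex operator algebras: reconstruction in all genera and extremal theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we study partition functions on the moduli of stable curves whose factorization is prescribed on the low levels: in weights at most $m$, only Virasoro descendants of the vacuum cross a node. For central charges $c\ge\max(32,22m+4)$ divisible by $8$, we show that every solution in genus one extends to all genera. The same holds after twisting by any finite group or unitary fusion category. In particular, Witten's extremal partition functions of central charge $24k$ exist in all genera for every $k\ge2$. As an application, we construct extremal vertex operator algebras of these central charges in rigid symmetric monoidal categories. Their existence in vector spaces remains open.
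\end{abstract}

\keywords{vertex operator algebra, conformal block, twisted sector, extremal partition function, moduli of curves}
\subjclass[2020]{17B69, 81T40, 14H10}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about recovering a conformal field theory from its lowest levels. In genus zero, Gao, Liu and Zhu \cite{GLZ} rebuilt twisted correlation functions from their restrictions to the bottom levels of the modules involved. We take up the corresponding problem on stable curves of every genus. There the difficulty is existence. Prescribing the low levels imposes conditions along the whole boundary of the moduli space, and it is not clear that any modular invariant object satisfies them.

The best known instance concerns \emph{extremal} vertex operator algebras (VOAs). Following H\"ohn \cite{Hoehn}, a holomorphic VOA of central charge $c$ is extremal if it coincides with its Virasoro subVOA in all weights at most $c/24$. This is the largest gap that a modular character allows. The moonshine module is extremal with $c=24$, and there are examples with $c=32$ and $c=40$. Witten \cite{Witten} proposed the extremal VOAs of central charge $24k$ as the duals of pure gravity in three dimensions. For $k\ge2$ they have been neither constructed nor ruled out; see \cite{Gaberdiel} for a conjectural obstruction.

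A second instance comes from \emph{orbifold theory}. When a finite group $G$ acts on a holomorphic VOA, the twisted modules make its partition function depend on a $G$-bundle over the curve. More generally, the \emph{reconstruction conjecture} predicts that the Drinfeld center of every unitary fusion category is the module category of a strongly rational VOA. For finite groups with a $3$-cocycle this is now a theorem, by the work of Evans--Gannon and Gannon--Riesen together with Riesen's proof of the orbifold conjecture; see \cite{EG,Riesen}. That construction gives no control over the gap, and the conjecture is open for general fusion categories.

Friedan and Shenker \cite{FS} proposed to describe a theory by its partition functions in all genera, tied together by their behavior at the nodes. For holomorphic VOAs these functions are \emph{Teichm\"uller modular forms} of weight $c/2$ \cite{Codogni,CC}. This gives a test for both existence problems, one genus at a time. For extremal theories, Witten \cite{Witten} carried out the test for $k=2$ on hyperelliptic curves, and Gaiotto and Yin \cite{GY} carried it out in genus two for $k=2,3$. Yin \cite{Yin} proposed a sum over handlebodies as a candidate in higher genus. As far as we know, it has been open for every $k\ge2$ whether the test can be passed in all genera.

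In the present work, we show that it can always be passed. Let $\E$ be the Turaev--Viro theory of a unitary fusion category, possibly trivial. We consider sections $Z_g$ of a bundle $\cV=\lambda^{c/2}\otimes\E$ on a moduli stack $\cB_g$ of twisted stable curves, where $\lambda$ is the Hodge line bundle. A system $(Z_g)$ has \emph{gap $m$} if, up to order $m$ in the sewing parameter of any node, it is obtained by sewing Virasoro descendants of the vacuum in lower genus. Write $\Par_g$ for the set of such systems in genera at most $g$. Our first main theorem (Theorem~\ref{thm:boundary}) says that the conditions at the different nodes are always compatible. They amount to prescribing $Z_g$ on a thickening $D$ of the boundary.

Our second main theorem (Theorem~\ref{thm:extension}) says that these boundary values are always attained. The obstruction lies in $H^1(\cB_g,\cV(-D))$. For $g\ge2$ the bundle $\cV(-D)$ is the product of the canonical bundle, a flat unitary bundle, and a line bundle of class
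\[
 \Bigl(\frac c2-13\Bigr)\lambda-(m-1)\delta ,
\]
where $\delta$ is the boundary class. This class is nef and big when $m\ge1$ and $c\ge\max(32,22m+4)$, so the obstruction vanishes. The range does not depend on $g$, and it contains the extremal case $c=24m$ exactly when $m\ge2$.

The two theorems are summarized by the following Cartesian square, whose vertical arrows are surjective for $g\ge2$:
\[
\begin{tikzcd}[column sep=1in,row sep=0.45in]
\Par_g \arrow[r,"Z\mapsto Z_g"]\arrow[d,two heads] & H^0(\cB_g,\cV)\arrow[d,two heads,"\text{Theorem \ref{thm:extension}}"]\\
\Par_{g-1}\arrow[r,"\text{Theorem \ref{thm:boundary}}"] & H^0(D,\cV|_D).
\end{tikzcd}
\]
Thus genus one is the only obstruction. We deduce in Theorem~\ref{thm:existence} that, for $c$ divisible by $8$, systems with gap $m$ exist in all genera
\begin{itemize}
\item for every unitary fusion category, whenever $1\le m<c/24$;
\item without twisting, also when $m=c/24\ge2$.
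\end{itemize}
Such a system factorizes to all orders, with primary fields only in weights greater than $m$ (Proposition~\ref{prop:allorders}).

Furthermore, every untwisted system is the system of partition functions of a VOA in some rigid symmetric monoidal category (Theorem~\ref{thm:voa}). So extremal VOAs of every central charge $24k$, $k\ge2$, exist in such categories. This does not settle their existence in vector spaces, nor the reconstruction conjecture. It does show that a proof of nonexistence of extremal VOAs needs an input beyond the VOA identities, traces and modular invariance in all genera, such as positivity or the special properties of finite-dimensional vector spaces.

Several ideas come from earlier work. The sewing formalism is that of Tsuchiya--Ueno--Yamada \cite{TUY}, and Lemma~\ref{lem:descent} is a form of the description of the formal neighborhood of the boundary in \cite{Polishchuk}. Quantum representations are viewed as local systems on twisted moduli stacks in \cite{DE}. The positivity of $12\lambda-\delta$ is used to count states of three-dimensional gravity in \cite{Maloney,Eberhardt}. Carpi and Codogni \cite{CC} relate the uniqueness of partition functions to slopes of divisors, which concerns $H^0$; our existence theorem concerns $H^1$. The category in \S\ref{sec:voa} is an instance of the universal construction of \cite{BHMV}, and field theories valued in such categories are discussed in \cite{BR}.

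The paper is organized as follows. In \S\ref{sec:space}, we introduce the bundle $\cV$ and the space of twisted restricted partition functions. In \S\ref{sec:boundary}, we construct the boundary values. In \S\ref{sec:extension}, we extend them over the moduli stack. In \S\ref{sec:voa}, we construct the VOAs. Finally, in \S\ref{sec:examples}, we treat extremal theories and finite groups.

\subsection*{Convention}
A term appears in \concept{bold} where it is defined. We work over $\C$, and $\N$ contains $0$. Curves may be disconnected; the bundles and sections attached to a disconnected curve are the tensor products of those attached to its components. We use one letter for a local system and the flat bundle it defines. On proper stacks we identify algebraic and analytic coherent sheaves.

\section{Space of twisted partition functions}\label{sec:space}

\subsection{Preliminaries}

\emph{Throughout the paper, $c$ is a positive multiple of $8$.} Let $W$ be the tensor product of $c/8$ copies of the level one affine VOA of type $E_8$. It is holomorphic of central charge $c$, and it serves only to fix a line bundle and its sewing maps. Let $U\subset W$ be the subVOA generated by the conformal vector $\omega$.

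\subsubsection*{Virasoro modules}
Since $c>1$, the Kac determinant formula \cite{KR} has two consequences. The Virasoro module $U$ is irreducible and is generated by $\vac$ subject only to $L_k\vac=0$ for $k\ge-1$. The Verma module $M(c,h)$ is irreducible for $h>0$.

Let $M$ be $U$, $W$ or $M(c,h)$ with $h>0$. It has a nondegenerate symmetric form with $(L_kv,w)=(v,L_{-k}w)$, and we take the lowest weight vector to have norm $1$. Let $\gamma^M_n\in M_n\otimes M_n$ be the tensor dual to this form on the weight space $M_n$, and put
\[
 \gamma^M=\sum_n q^n\gamma^M_n .
\]
Given two commuting Virasoro actions $L^x$ and $L^y$, the \concept{neck operators} on series in $q$ are
\begin{equation}\label{eq:neck}
 L^x_k-q^kL^y_{-k},\qquad L^y_k-q^kL^x_{-k}\quad(k\ge1),\qquad
 L^x_0-q\partial_q,\qquad L^y_0-q\partial_q .
\end{equation}
Invariance of the form gives $(L_k\otimes1)\gamma^M_n=(1\otimes L_{-k})\gamma^M_{n-k}$. Hence \emph{the neck operators annihilate $\gamma^M$}.

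\subsubsection*{Twisted curves and sewing}
Fix an integer $r\ge1$. For $2g-2+n>0$, let $\cB_{g,n}$ be the moduli stack of stable $n$-pointed twisted curves with stabilizer $\mu_r$ at every node and none at the marked points \cite{Chiodo}. We use only the following description of it.

The stack $\cB_{g,n}$ is a smooth proper Deligne--Mumford stack. Its map $\pi$ to $\Mb_{g,n}$ is an isomorphism over the smooth curves and on coarse spaces. Near a curve with $s$ nodes it has a \concept{chart} with coordinates $t_1,\dots,t_s,\dots$, in which the $i$th node of the underlying curve has equation $x_iy_i=t_i^r$. The boundary $\Delta$ is given by $t_1\cdots t_s=0$. If $\delta$ is the boundary of $\Mb_{g,n}$, then
\begin{equation}\label{eq:root}
 \pi^*\delta=r\Delta,\qquad K_{\cB_{g,n}}+\Delta=\pi^*(K_{\Mb_{g,n}}+\delta).
\end{equation}
We write $\cB_g=\cB_{g,0}$ for $g\ge2$, and $\cB_1=\cB_{1,1}$.

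Let $\hB_{g,n}$ be the moduli of such curves with a formal coordinate at each marked point. Let $\hB'$ be either $\hB_{g-1,n+2}$ or a product $\hB_{g_1,n_1+1}\times\hB_{g_2,n_2+1}$ with $g_1+g_2=g$ and $n_1+n_2=n$. Call the two extra coordinates $x$ and $y$, and call the other marked points \concept{outer}. Joining the two extra points by the neck
\[
 xy=q,\qquad q=t^r,
\]
defines a \concept{sewing map} $\xi\colon\hB'\times\operatorname{Spf}\C[[t]]\to\hB_{g,n}$. We write $\xi_0$ for its restriction to $t=0$. Every branch of $\Delta$ arises in this way.

\subsubsection*{The line bundle of coinvariants}
The following facts are standard. For (L1) and (L3) see \cite{TUY,DGT24}, and \cite{DGT22} for the Chern class. For (L2) and (L4) see \cite{FBZ,DGT21}. A coordinate on $\PP^1$ is called \concept{M\"obius} if it is a fractional linear function.

\begin{proposition}\label{prop:L}
The coinvariants of $W$ have the following properties.
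\begin{enumerate}[label=\textup{(L\arabic*)}]
\item They form a line bundle $\cL$ on each $\Mb_{g,n}$, compatible with forgetting marked points, and $c_1(\cL)=\frac c2\lambda$. Each $w\in W^{\otimes n}$ defines a section $[w]$ over $\hB_{g,n}$, and $[w\otimes\vac]$ is the pullback of $[w]$. These sections generate $\cL$ wherever every irreducible component carries a marked point.
\item There are $n$ commuting Virasoro actions $L^{(i)}$ of central charge $c$ on $\cL$ over $\hB_{g,n}$, by first order differential operators, with $L^{(i)}_k[w]=[L^{(i)}_kw]$. The symbol of $-L_k^{(i)}$ is the vector field that reglues the $i$th disc by $x_i\mapsto x_i+\epsilon x_i^{k+1}$.
\item For every sewing map there is an isomorphism $\xi^*\cL\cong\cL[[t]]$ over $\hB'$ that takes $\xi^*[w]$ to $[w\otimes\gamma^W]$.
\item In genus zero $[\vac^{\otimes n}]$ vanishes nowhere, and $[w]/[\vac^{\otimes n}]$ is the usual correlation function. In particular, on a smooth curve whose last coordinate is M\"obius,
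\[
 [\vac^{\otimes(n-1)}\otimes w]=(w,\vac)\,[\vac^{\otimes n}].
\]
\end{enumerate}
\end{proposition}

Local statements about $\cL$ can be checked after adding auxiliary marked points. We may therefore always assume that the sections $[w]$ generate it.

\subsection{Twisting by a topological field theory}

\begin{definition}\label{def:twisting}
A \concept{twisting} is an oriented three-dimensional topological field theory $\E$, in the sense of Atiyah, with two properties. The mapping class group of each closed surface $\Sigma$ acts unitarily on $\E(\Sigma)$, and the $r$th power of every Dehn twist acts trivially. We write $b\in\E(S^2)$ for the state of the $3$-ball.
\end{definition}

The \concept{trivial twisting} has $\E(\Sigma)=\C$ and $r=1$. The Turaev--Viro theory of any unitary fusion category is a twisting \cite{Turaev,TV}. For $r$ one takes the order of the ribbon twist of the Drinfeld center, which is finite by Vafa's theorem \cite{Vafa}.

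\begin{construction}\label{con:iota}
The spaces $\E(C)$ form a unitary local system on the moduli of smooth curves; marked points play no role. In a chart, its monodromy around $t_i=0$ is the $r$th power of a Dehn twist. So it extends to a unitary local system $\E$ on $\cB_{g,n}$, compatible with forgetting points. For a sewing map, the flat connection identifies $\xi^*\E$ with $(\xi_0^*\E)[[t]]$.

Let $C'$ be a smooth curve in $\hB'$. Choose holomorphic coordinates with the same first derivatives as $x$ and $y$, and let $C_t$ be the curve sewn with small $t\ne0$. Attaching a $1$-handle to $C'\times[0,1]$ along the two coordinate discs gives a cobordism from $C'$ to $C_t$, and hence a map $\E(C')\to\E(C_t)$. By isotopy invariance this is a morphism of local systems. It extends across the boundary of $\hB'$ because both local systems do. We denote it by
\[
 \iota\colon\E\longrightarrow\xi_0^*\E .
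\]
It is symmetric in $x$ and $y$. The maps $\iota$ of two different nodes commute, since disjoint handles can be attached in either order. If $C'=\PP^1\sqcup C''$, then $\iota(b\otimes e)=e$ for $e\in\E(C'')$, since the handle cancels the ball.
\end{construction}

Put $\cV=\cL\otimes\E$. The Virasoro actions extend to $\cV$ by means of the flat connection on $\E$. For a sewing map put $\cV^\xi=\cL\otimes\xi_0^*\E$, a bundle on $\hB'$. Then we have
\[
 \xi^*\cV=\cV^\xi[[t]],\qquad \iota\colon\cV\longrightarrow\cV^\xi ,
\]
and $\iota$ commutes with all the Virasoro actions on $\hB'$.

\begin{lemma}\label{lem:basic}
Let $s$ be a local section of $\cV$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The pullback of $s$ under forgetting the $i$th point is annihilated by $L^{(i)}_k$ for $k\ge-1$. This pullback commutes with the Virasoro actions at the other points.
\item The map $\xi^*$ commutes with the Virasoro actions at the outer points.
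\item The neck operators annihilate $\xi^*s$.
\item The identifications $\xi^*\cV=\cV^\xi[[t]]$ for two different nodes commute.
\end{enumerate}
\end{lemma}
\begin{proof}
Locally $s$ is a sum of terms $f\cdot[w]\otimes e$, where $f$ is a function and $e$ is horizontal. So it suffices to check each statement on $[w]$ and on $f$. On $[w]$, all four follow from (L1)--(L3) and from the fact that the neck operators annihilate $\gamma^W$.

On $f$, they are statements about vector fields. For (i), regluing with $k\ge-1$ changes only the marked point and its coordinate. For (ii) and (iv), operations in disjoint discs commute.

For (iii), the symbols of \eqref{eq:neck} must be tangent to the fibers of $\xi$. The vector field $x^k(x\partial_x-y\partial_y)$ is an infinitesimal automorphism of the neck $xy=q$. It restricts to $x^{k+1}\partial_x$ on the punctured $x$-disc and to $-q^ky^{1-k}\partial_y$ on the punctured $y$-disc. Regluing by this pair therefore leaves the sewn curve unchanged. This treats $L^x_k-q^kL^y_{-k}$. Rescaling $x$ and $q$ by the same factor also leaves the sewn curve unchanged, which treats $L_0^x-q\partial_q$. The other two families are symmetric to these.
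\end{proof}

\subsection{Space of twisted restricted partition functions}

\begin{construction}\label{con:cor}
Let $Z_g\in H^0(\cB_g,\cV)$ for some $g\ge1$, and pull it back to $\hB_{g,n}$. In genus zero, always take the section $Z_0=[\vac^{\otimes n}]\otimes b$.

In genus one, the pullback does not depend on which marked point is kept. Indeed, $[\vac]\ne0$ by (L3) and (L4), so $Z_1=[\vac]\otimes e$ for a meromorphic section $e$ of $\E$. A translation carries one marked point to any other, and it acts trivially on $\E(C)$ because it is isotopic to the identity.

By Lemma~\ref{lem:basic}(i), after adding auxiliary points if necessary, the pullback is annihilated by all $L^{(i)}_k$ with $k\ge-1$. Hence there is a unique homomorphism of modules over $n$ Virasoro algebras
\[
 U^{\otimes n}\longrightarrow H^0(\hB_{g,n},\cV),\qquad v\longmapsto Z(v),
\]
which sends $\vac^{\otimes n}$ to the pullback of $Z_g$. We call the sections $Z(v)$ the \concept{correlation functions}. They are symmetric in the marked points, and a point carrying $\vac$ can be forgotten.
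\end{construction}

\begin{definition}\label{def:gap}
Let $m\ge1$ be an integer. A sequence $Z=(Z_g)_{g\ge1}$ with $Z_g\in H^0(\cB_g,\cV)$ is a \concept{system of twisted restricted partition functions with gap $m$} if
\begin{equation}\label{eq:fact}
 \xi^*Z_g\equiv\sum_{h=0}^m q^h\,\iota Z(\gamma^U_h)\pmod{t^{mr+1}}
\end{equation}
for every $g\ge1$ and every sewing map into $\cB_g$. On the right, $\gamma_h^U$ is inserted at $x$ and $y$; for $g=1$ the outer point carries $\vac$. We write $\Par_g$ for the set of tuples $(Z_1,\dots,Z_g)$ satisfying \eqref{eq:fact} in genera at most $g$. Thus $\Par_0$ is a point.
\end{definition}

\begin{remark}
The right side of \eqref{eq:fact} involves only genera less than $g$. For the trivial twisting, \eqref{eq:fact} is the sewing formula for a holomorphic VOA $V$ with $V_h=U_h$ for $h\le m$, truncated at weight $m$. For a general twisting it also requires every nonvacuum sector to begin above weight $m$.
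\end{remark}

\section{Reconstructing the boundary values from lower genus}\label{sec:boundary}

In this section, we show that the right sides of \eqref{eq:fact} fit together into one section on a thickening of the boundary.

\subsection{Independence of the coordinates}

Suppose that a series $t^jd_j+O(t^{j+1})$ in $\cV^\xi[[t]]$ is annihilated by the neck operators modulo $t^{j+1}$. Then
\begin{equation}\label{eq:primary}
 L^x_kd_j=L^y_kd_j=0\quad(k\ge1),\qquad L_0^xd_j=L^y_0d_j=\tfrac jr\,d_j .
\end{equation}

\begin{lemma}\label{lem:descent}
Fix a polydisc chart of $\cB_g$, one of its nodes with parameter $t_i$, and an ordering of the two branches of that node. Let $\xi$ be the corresponding sewing map. Let $d$ be a section of $\cV^\xi[t]/(t^a)$ annihilated by the neck operators; for $g=1$ assume that $d$ is independent of the outer coordinate. Then $d=\xi^*F$ for a unique section $F$ of $\cV$ on $\{t_i^a=0\}$.
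\end{lemma}
\begin{proof}
Let $\mathcal I=(t_i)$. Over the branch $\{t_i=0\}$, the map $\xi_0$ is a torsor under the group of triples $(\alpha,\beta,\rho)$. Here $\alpha$ and $\beta$ are changes of the coordinates $x$ and $y$, and $\rho^r=\alpha'(0)\beta'(0)$. The parameter $t$ trivializes $\xi_0^*(\mathcal I/\mathcal I^2)$ and is rescaled by $\rho$.

This group is connected, so invariance under it can be tested on its Lie algebra. By Lemma~\ref{lem:basic}(iii), the Lie algebra acts through the leading parts of the neck operators. Hence $\xi^*$ identifies the sections of $\cV\otimes\mathcal I^j/\mathcal I^{j+1}$ with the expressions $t^jd_j$ that satisfy \eqref{eq:primary}. This gives uniqueness.

For existence, suppose that $d\equiv\xi^*F\pmod{t^j}$ with $j<a$. By Lemma~\ref{lem:basic}(iii), the neck operators annihilate $d-\xi^*F$. So its coefficient of $t^j$ satisfies \eqref{eq:primary} and comes from a section of $\cV\otimes\mathcal I^j/\mathcal I^{j+1}$. Lift that section to the chart and add it to $F$. The lemma follows by induction on $j$.
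\end{proof}

\subsection{Factorization of the correlation functions}

Definition~\ref{def:gap} concerns curves without insertions. We need it with insertions, including at nodes that disappear when the marked points are forgotten.

\begin{lemma}\label{lem:tail}
Let $\xi$ be a separating sewing map into $\hB_{g,n}$ with one side of genus zero. For any $Z_g\in H^0(\cB_g,\cV)$, or for $Z_0$ when $g=0$, and for any $v\in U^{\otimes n}$, we have
\[
 \xi^*Z(v)=\iota Z(v\otimes\gamma^U).
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:basic}(ii), both sides are equivariant for the outer Virasoro actions. So we may take $v=\vac^{\otimes n}$. We may also add auxiliary points, and restrict to the dense locus where $C'=\PP^1\sqcup C''$ is smooth. Let $x$ be the coordinate on the side $\PP^1$.

The neck operators annihilate the difference of the two sides. If it is nonzero, its lowest coefficient satisfies \eqref{eq:primary}, so the vanishing of that coefficient does not depend on the choice of $x$. It therefore suffices to prove the identity when $x$ is M\"obius.

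In that case (L4) shows that only $\gamma_0^U=\vac\otimes\vac$ contributes to the right side, which becomes $\iota(Z_0\otimes Z_g)$. After forgetting the marked points on $\PP^1$, the sewn family is the constant family $C''$. By (L4) again, the isomorphism (L3) takes $\xi^*[\vac\otimes\cdots\otimes\vac\otimes w]$ to $[\vac\otimes\cdots\otimes\vac]\otimes[w\otimes\vac]$, where $w$ is inserted on $C''$. So it is the identification (L1). Since $\iota(b\otimes e)=e$, the left side is also $\iota(Z_0\otimes Z_g)$.
\end{proof}

\begin{proposition}\label{prop:insertions}
Let $Z\in\Par_g$. For every sewing map into $\hB_{g',n}$ with $g'\le g$, and every $v\in U^{\otimes n}$, we have
\[
 \xi^*Z(v)\equiv\iota Z(v\otimes\gamma^U)\pmod{t^{mr+1}} .
\]
\end{proposition}
\begin{proof}
As before, we may take $v=\vac^{\otimes n}$ and restrict to the locus where $C'$ is smooth. If the node is separating and one side has genus zero, apply Lemma~\ref{lem:tail}. Otherwise the node survives when we forget the outer points, keeping one of them if $g'=1$. The congruence is then the pullback of \eqref{eq:fact}.
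\end{proof}

\subsection{Gluing along the boundary}

Let $D=(mr+1)\Delta$, regarded as a closed substack of $\cB_g$. We now prove the first main theorem.

\begin{theorem}\label{thm:boundary}
Let $g\ge1$ and $Z\in\Par_{g-1}$. There is a section $\partial Z\in H^0(D,\cV|_D)$ such that a section $Z_g\in H^0(\cB_g,\cV)$ satisfies \eqref{eq:fact} if and only if $Z_g|_D=\partial Z$.
\end{theorem}
\begin{proof}
Put $a=mr+1$. In a chart, $D$ is given by $(t_1\cdots t_s)^a=0$. Let $D_i=\{t_i^a=0\}$. A section of $\cV$ on $D$ is the same as a collection of sections on the $D_i$ that agree on each $D_i\cap D_j$. To see this, trivialize $\cV$ and compare Taylor coefficients in $t_1,\dots,t_s$.

Let $\xi_i$ be the sewing map of the $i$th node. The series $\iota_iZ(\gamma^U)$ involves only genera less than $g$, and the neck operators annihilate it. By Lemma~\ref{lem:descent}, there is a unique section $F_i$ on $D_i$ with
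\[
 \xi_i^*F_i\equiv\iota_iZ(\gamma^U)\pmod{t^a}.
\]
It does not depend on the ordering of the two branches, because $\gamma^U$, $\iota_i$ and the correlation functions are symmetric.

We compare $F_i$ and $F_j$ for $i\ne j$. Let $\xi_{ij}$ sew both nodes, with parameters $t$ and $t'$, and put $q'=t'^{\,r}$. We can sew the $j$th node first and treat the two points over the $i$th node as outer points. At that stage every component has genus less than $g$, so Proposition~\ref{prop:insertions} applies to each $Z(\gamma^U_h)$. It gives
\[
 \xi_{ij}^*F_i\equiv\sum_{h,h'\le m}q^hq'^{\,h'}\,\iota_i\iota_jZ(\gamma_h^U\otimes\gamma^U_{h'})\pmod{t^a,\ t'^{\,a}} .
\]
By Lemma~\ref{lem:basic}(iv) and $\iota_i\iota_j=\iota_j\iota_i$, the same expression equals $\xi_{ij}^*F_j$.

Filter the sections on $D_i\cap D_j$ by powers of $t_i$ and $t_j$. On each graded piece, $\xi_{ij}^*$ is the pullback to a torsor of coordinates, and so it is injective. Hence $F_i=F_j$ on $D_i\cap D_j$, and the $F_i$ define a section on $D$ in the chart.

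By the uniqueness in Lemma~\ref{lem:descent}, these sections agree under changes of chart. They define $\partial Z$. The same uniqueness shows that \eqref{eq:fact} is equivalent to $Z_g|_D=\partial Z$.
\end{proof}

\section{Reconstructing twisted partition functions from their boundary values}\label{sec:extension}

\subsection{Vanishing of the obstruction}

\begin{lemma}\label{lem:KV}
Let $\mathcal X$ be a smooth proper Deligne--Mumford stack with projective coarse space. Let $E$ be a flat unitary bundle and $N$ a nef and big line bundle on $\mathcal X$. Then $H^i(\mathcal X,K_{\mathcal X}\otimes E\otimes N)=0$ for $i>0$.
\end{lemma}
\begin{proof}
A flat unitary bundle is Nakano semipositive. For a smooth projective variety, the assertion is therefore the Kawamata--Viehweg theorem with Nakano semipositive coefficients \cite{Fujino}.

In general, there is a finite flat surjection $f\colon X\to\mathcal X$ from a smooth projective scheme \cite{KV,Kresch}. The trace splits $\mathcal O_{\mathcal X}\to f_*\mathcal O_X$. By duality, $K_{\mathcal X}$ is a direct summand of $f_*K_X$. So our group is a summand of $H^i(X,K_X\otimes f^*E\otimes f^*N)$, which vanishes.
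\end{proof}

\begin{lemma}\label{lem:nef}
Let $g\ge2$. If $\alpha>0$ and $\alpha\ge11\beta\ge0$, then $\alpha\lambda-\beta\delta$ is nef and big on $\Mb_g$.
\end{lemma}
\begin{proof}
The class $\lambda$ is nef and big. By Cornalba and Harris \cite{CH}, $\alpha\lambda-\beta\delta$ is ample when $\alpha>11\beta>0$. So $11\lambda-\delta$ is nef, and it remains to show that it is big.

For $g=2$, Mumford's relation $10\lambda=\delta_0+2\delta_1$ \cite{Mumford} gives $11\lambda-\delta=\lambda+\delta_1$. For $g\ge3$, the divisor of curves with a vanishing theta-null has class a positive multiple of
\[
 (2^g+1)\lambda-2^{g-3}\delta_0-\sum_{i\ge1}(2^i-1)(2^{g-i}-1)\delta_i
\]
by \cite{Teixidor}. After division by $2^{g-3}$, the coefficient of $\lambda$ is at most $9$ and that of each $-\delta_i$ is at least $1$. In both cases, $11\lambda-\delta$ is a positive multiple of $\lambda$ plus an effective class.
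\end{proof}

\subsection{Extension to all genera}

We can now prove the second main theorem.

\begin{theorem}\label{thm:extension}
Let $\E$ be any twisting. Assume that $m\ge1$ and $c\ge\max(32,22m+4)$. Then for every $g\ge2$ the map $\Par_g\to\Par_{g-1}$ is surjective. Each fiber is an affine space over $H^0(\cB_g,\cV(-D))$, and its dimension is the Euler characteristic of $\cV(-D)$.
\end{theorem}
\begin{proof}
We have $K_{\Mb_g}=13\lambda-2\delta$ \cite{HM}. By \eqref{eq:root} and (L1), omitting $\pi^*$,
\[
 K_{\cB_g}=13\lambda-\delta-\Delta,\qquad c_1(\cL(-D))=\frac c2\lambda-m\delta-\Delta .
\]
So $\cV(-D)=K_{\cB_g}\otimes\E\otimes N$, where
\[
 c_1(N)=\Bigl(\frac c2-13\Bigr)\lambda-(m-1)\delta .
\]
The hypotheses give $\frac c2-13>0$ and $\frac c2-13\ge11(m-1)\ge0$. By Lemmas~\ref{lem:nef} and~\ref{lem:KV}, all higher cohomology of $\cV(-D)$ vanishes. Therefore the sequence
\[
 0\longrightarrow H^0(\cB_g,\cV(-D))\longrightarrow H^0(\cB_g,\cV)\longrightarrow H^0(D,\cV|_D)\longrightarrow0
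\]
is exact. By Theorem~\ref{thm:boundary}, the fiber over $Z\in\Par_{g-1}$ is the preimage of $\partial Z$.
\end{proof}

\begin{theorem}\label{thm:existence}
A system of twisted restricted partition functions with gap $m$ exists in all genera in each of the following cases:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\E$ is any twisting and $1\le m<c/24$;
\item $\E$ is trivial and $m=c/24\ge2$.
\end{enumerate}
\end{theorem}
\begin{proof}
In case (i) we have $c\ge24m+8$, since $8$ divides $c$. In case (ii) we have $c=24m\ge22m+4$. So Theorem~\ref{thm:extension} applies in both cases, and it suffices to find $Z_1$.

On $\Mb_{1,1}$ we have $\delta=12\lambda$ and $K+\delta=2\lambda$, and $\lambda$ generates the Picard group. Hence on $\cB_1$,
\[
 \cV(-D)\cong K_{\cB_1}\otimes\E\otimes\lambda^{c/2-12m-2}.
\]
In case (i) the exponent is positive, so $H^1$ vanishes by Lemma~\ref{lem:KV}. In case (ii), $H^1$ is dual to $H^0(\Mb_{1,1},\lambda^2)$. This is the space of modular forms of weight $2$ for $\mathrm{SL}_2(\Z)$, which is zero. In both cases the boundary value given by Theorem~\ref{thm:boundary} extends to $\cB_1$.
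\end{proof}

\subsection{Factorization to all orders}

Condition \eqref{eq:fact} is truncated. It nevertheless implies the full decomposition into Virasoro conformal blocks.

\begin{proposition}\label{prop:allorders}
Let $Z$ be a system with gap $m$, and let $\xi$ be a sewing map into $\cB_g$. There are homomorphisms of modules over two Virasoro algebras
\[
 \Phi_h\colon M(c,h)\otimes M(c,h)\longrightarrow H^0(\hB',\cV^\xi),\qquad h\in\tfrac1r\Z,\quad h>m,
\]
such that
\[
 \xi^*Z_g=\iota Z(\gamma^U)+\sum_{h>m}\Phi_h\bigl(\gamma^{M(c,h)}\bigr).
\]
\end{proposition}
\begin{proof}
The neck operators annihilate $d=\xi^*Z_g-\iota Z(\gamma^U)$. If $d\ne0$, let $t^jd_j$ be its lowest term. Then $j>mr$. By \eqref{eq:primary}, $d_j$ is a lowest weight vector of weight $h=j/r$ for both Virasoro actions, so it defines $\Phi_h$. The series $\Phi_h(\gamma^{M(c,h)})$ has the same lowest term and is annihilated by the neck operators. Subtract it from $d$ and repeat.
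\end{proof}

\section{Vertex operator algebras in monoidal categories}\label{sec:voa}

In this section the twisting is trivial, and $Z$ is a system with gap $m$.

\begin{definition}
Let $\cT$ be an additive, $\C$-linear, rigid symmetric monoidal category whose unit $\unit$ has endomorphism ring $\C$. A \concept{VOA in $\cT$} consists of objects $V_h$ for $h\in\N$, morphisms $\vac\colon\unit\to V_0$ and $\omega\colon\unit\to V_2$, and morphisms
\[
 Y(z)\colon V_{h_1}\otimes V_{h_2}\longrightarrow V_{h_3},\qquad Y(z)=z^{h_3-h_1-h_2}Y(1).
\]
They must satisfy the vacuum and creation properties, the Jacobi identity, the Virasoro relations, $L_0|_{V_h}=h$, and the $L_{-1}$-derivative property. For fixed weights, each coefficient of each axiom is an equality between finite sums of morphisms.
\end{definition}

\subsection{Diagrams and their amplitudes}

\begin{construction}\label{con:diagram}
A \concept{sphere} is a copy of $\PP^1$ with finitely many marked points carrying M\"obius coordinates. Each marked point is either a \concept{label}, carrying a vector of $U$, or a \concept{leg}, carrying a weight in $\N$. A \concept{diagram} is a finite set of spheres in which some pairs of legs of equal weight are joined into edges. It is \concept{closed} if no leg is left free.

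Let $\Gamma$ be closed. Add labels $\vac$ to make every sphere stable, and sew every edge $e$ with its own parameter $q_e$. Pull back the correlation function $Z(v)$ of the labels. By (L3) and (L4), the result is a power series in the $q_e$ times the product of the sections $[\vac\otimes\cdots\otimes\vac]$ of the spheres. The \concept{amplitude} $\langle\Gamma\rangle$ is the coefficient of $\prod_eq_e^{h_e}$, where $h_e$ is the weight of $e$. By (L1), it does not depend on the added labels.
\end{construction}

The same definition makes sense when a sphere is replaced by any point of $\hB_{0,n}$. So the amplitude is a regular function of that point.

\begin{lemma}\label{lem:amplitude}
Amplitudes have the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Multiplying the coordinate at a leg or label of weight $h$ by $\mu$ multiplies the amplitude by $\mu^{-h}$.
\item Let an edge join two different spheres, and let $\Gamma_h$ be the diagram in which it has weight $h$. Let $\Gamma(q)$ be the diagram in which these two spheres are sewn into one with complex parameter $q$. Then $\langle\Gamma(q)\rangle$ is a rational function with Taylor series $\sum_hq^h\langle\Gamma_h\rangle$.
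\item Take a sphere with legs at $0$ and $\infty$, with coordinates $\zeta$ and $1/\zeta$. Let $A$ be the amplitude as a function of this sphere. Adding the label $\omega$ at $z$, with coordinate $\zeta-z$, gives the amplitude
\[
 \sum_{k\ge-1}z^{-k-2}L_k^{(0)}A+\sum_{k\ge2}z^{k-2}L_k^{(\infty)}A .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For a leg, (i) is the neck equation $L_0^x=q\partial_q$. For a label, it is (L2).

For (ii), pull back the regular function on $\hB_{0,n}$ along the sewing map of the two spheres. Since the coordinates are M\"obius, this sewing map is the expansion at $q=0$ of an algebraic family. It preserves the vacuum sections by (L3) and (L4). Now use Lemma~\ref{lem:basic}(iv).

For (iii), the new amplitude is $L_{-2}^{(z)}A$ by Lemma~\ref{lem:basic}(ii). Consider the operator attached to the vector field $(\zeta-z)^{-1}\partial_\zeta$ by its expansions at all the marked points. The vector field is regular away from these points, so the operator has zero symbol. It annihilates each $[w]$ by the Ward identity of $W$. Hence it is zero. Applying it to $A$ gives the formula, since $L_k$ with $k\ge-1$ acts by zero at the auxiliary points.
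\end{proof}

\subsection{The vertex operator algebra of a system}

\begin{theorem}\label{thm:voa}
There are a category $\cT$ and a VOA $V$ of central charge $c$ in $\cT$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a homomorphism of VOAs $U\otimes\unit\to V$ which is an isomorphism in weights at most $m$.
\item Each $V_h$ is self-dual. Every connected closed graph of genus $g\ge1$ built from $Y$ and these dualities evaluates to the corresponding Taylor coefficient of $Z_g$. In particular, $\sum_h\dim(V_h)q^h$ is the expansion of $Z_1$ at the cusp.
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{The category.} The objects are finite words in $\N$. A morphism between two words is a linear combination of diagrams whose free legs are indexed by the letters of both words. We set a morphism equal to zero if its amplitude vanishes in every \emph{closure}, that is, whenever its legs are joined to those of any other diagram. Composition joins legs, the tensor product is disjoint union, and the symmetry permutes legs. These operations preserve the zero morphisms. Amplitudes are multiplicative on disjoint unions, so the endomorphism ring of the empty word $\unit$ is $\C$.

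Let $I_{h,h'}$ be the sphere with legs of weights $h$ at $0$ and $h'$ at $\infty$, with coordinates $\zeta$ and $1/\zeta$. Sewing its second leg to a leg with coordinate $x$ replaces $x$ by $x/q$. By Lemma~\ref{lem:amplitude}(i) and (ii), $I_{h,h'}$ is zero for $h\ne h'$, and $I_{h,h}$ is the identity of the one-letter word $V_h=(h)$. Used as a cup and a cap, $I_{h,h}$ makes $V_h$ self-dual. Let $\cT$ be the additive envelope of this category.

\emph{The Jacobi identity.} Let $Y(z)$ be the sphere with legs at $z$, $0$ and $\infty$, with coordinates $\zeta-z$, $\zeta$ and $1/\zeta$. It has the required homogeneity by Lemma~\ref{lem:amplitude}(i).

Fix a closure of the analogous sphere with legs at $z_1$, $z_2$, $0$ and $\infty$. Its amplitude lies in $\C[z_1^{\pm1},z_2^{\pm1},(z_1-z_2)^{-1}]$. By Lemma~\ref{lem:amplitude}(i) and (ii), its expansions in the regions
\[
 |z_1|>|z_2|,\qquad |z_2|>|z_1|,\qquad |z_2|>|z_1-z_2|
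\]
are the closures of the two products and of the iterate of $Y$. The three expansions of such a function satisfy the Jacobi identity \cite{FHL}. So the identity holds in every closure, and hence in $\cT$.

\emph{The Virasoro subalgebra.} For $u\in U_h$, let $j(u)\colon\unit\to V_h$ be the sphere with label $u$ at $0$ and a leg at $\infty$. By Lemma~\ref{lem:amplitude}(i) and (ii), joining $j(u)$ to a leg turns that leg into the label $u$. The same sphere with a leg of any other weight is zero. By Lemma~\ref{lem:tail} and (L4), two labels $u$ at $z$ and $v$ at $0$ expand as the single label $Y(u,z)v$ at $0$. Hence
\[
 Y(z)\bigl(j(u)\otimes j(v)\bigr)=j\bigl(Y(u,z)v\bigr).
\]
Take $j(\vac)$ as the vacuum and $j(\omega)$ as the conformal vector. The Virasoro relations follow from the last formula and the Jacobi identity.

A label $\vac$ can be forgotten. So $Y(z)(j(\vac)\otimes-)$ is the identity. Likewise $Y(z)(-\otimes j(\vac))$ is the sphere with legs at $z$ and $\infty$, which is regular at $z=0$ and equals the identity there. These are the vacuum and creation properties.

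Compare the coefficients of $z^{-2}$ in Lemma~\ref{lem:amplitude}(iii) and use (i). This gives $L_0|_{V_h}=h$. The coefficient of $z^{-1}$ is the derivative with respect to the position of the leg at $0$. So $L_{-1}$ is the derivative of $Y(z)(-\otimes j(\vac))$ at $z=0$. The $L_{-1}$-derivative property then follows from the Jacobi identity as usual.

\emph{The low levels.} Let $h\le m$, and write $\gamma^U_h=\sum_ae_a\otimes e^a$ with dual bases. By Proposition~\ref{prop:insertions}, an edge of weight $h$ in any closed diagram can be replaced by the pair of labels $\gamma_h^U$. This says that
\[
 \mathrm{id}_{V_h}=\sum_aj(e_a)\circ j(e^a)^*,
\]
where $*$ denotes the dual morphism. By (L4) we also have $j(u)^*\circ j(v)=(u,v)$. Hence $j$ gives an isomorphism $U_h\otimes\unit\cong V_h$, which proves (i). Statement (ii) is the definition of the amplitude; the dimension of $V_h$ is the amplitude of $I_{h,h}$ joined to itself.
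\end{proof}

\begin{warn}
We do not claim that $\cT$ is abelian, that its morphism spaces are finite-dimensional, or that its trace form is positive. A symmetric monoidal $\C$-linear functor from $\cT$ to vector spaces would turn $V$ into an ordinary VOA with the same amplitudes. We do not know whether such a functor exists for any extremal system with $c=24k\ge48$.
\end{warn}

\section{Extremal theories and orbifolds}\label{sec:examples}

\subsection{The extremal case}
The Picard group of $\Mb_g$ is torsion-free \cite{AC,Mumford}, so $\cL\cong\lambda^{c/2}$. For the trivial twisting, the $Z_g$ are therefore Teichm\"uller modular forms of weight $c/2$ that are regular at the boundary.

\begin{corollary}
For every $k\ge2$ there are Teichm\"uller modular forms $Z_g$ of weight $12k$, for all $g\ge1$, with the factorization of an extremal VOA of central charge $24k$. They are the partition functions of an extremal VOA in a rigid symmetric monoidal category. Every solution in genera at most $g$ is part of such a system. If $k=5$ or $k\ge7$, there is a continuum of such systems.
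\end{corollary}
\begin{proof}
Apply Theorems~\ref{thm:existence}(ii), \ref{thm:voa} and~\ref{thm:extension} with $m=k$.

For the last statement, Igusa's cusp form $\chi_{10}$ has divisor $\delta_0+2\delta_1$ on $\Mb_2$. For the stated $k$ there is a nonzero Siegel modular form $f$ of genus two and weight $2k-10$. Then $\chi_{10}^{k+1}f$ is a nonzero section of $\lambda^{12k}(-(k+1)\delta)$. Any multiple of it can be added to $Z_2$, and each resulting element of $\Par_2$ extends to all genera.
\end{proof}

\subsection{The finite group case}
Let $G$ be a finite group and $\alpha\in H^3(G,\C^\times)$. The corresponding twisting is Dijkgraaf--Witten theory \cite{FQ}. Here $\E(C)$ is the space of sections of a line bundle, determined by $\alpha$, on the groupoid of $G$-bundles over $C$. A section of $\cV$ is thus a family of twisted partition functions $Z(C,P)$, one for each $G$-bundle $P$.

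\begin{corollary}
Let $1\le m<c/24$. For every pair $(G,\alpha)$ there are modular covariant twisted partition functions $Z(C,P)$ in all genera that satisfy \eqref{eq:fact}. In particular, $Z(C,P)$ vanishes to order greater than $m$ in $q$ at every node around which $P$ has nontrivial monodromy.
\end{corollary}
\begin{proof}
Existence is Theorem~\ref{thm:existence}(i). A $G$-bundle on $C_t$ extends over the cobordism of Construction~\ref{con:iota} only if its monodromy around the neck is trivial. So the right side of \eqref{eq:fact} vanishes on all other bundles.
\end{proof}

\begin{remark}
The same theorem applies to the Haagerup categories and to every other unitary fusion category, at each central charge $c\ge32$ divisible by $8$. Thus modular covariance and factorization in all genera give no obstruction to the reconstruction conjecture for unitary Drinfeld centers. We have not treated modular categories whose central charge is nonzero modulo $8$.
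\end{remark}

\end{document}
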